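\documentclass[10pt,reqno]{amsart}
\usepackage[top=30mm,bottom=30mm,inner=20mm,outer=20mm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Dom}{\mathscr{D}}
\newcommand{\Op}{\mathscr{L}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Return to equilibrium in quantum electrodynamics]{Return to equilibrium in quantum electrodynamics\\ with cutoffs at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Dirac field in a static external potential is coupled to the quantized radiation field and, by the Coulomb interaction, to itself. Ultraviolet and spatial cutoffs of arbitrary size are imposed. We prove that this system returns to equilibrium for every nonzero charge, every positive temperature and every strength of the external potential. The Liouvillean has a simple eigenvalue at zero and is otherwise purely absolutely continuous. In particular, the non-equilibrium steady states which bound states produce in the external field problem do not survive the interaction. Conversely, suppose that the electrons are thermal at high energy, but that the Fermi--Dirac or the Planck law is violated somewhere in the continuum. Then no normal stationary state exists and Araki's relative entropy diverges. Both results follow from the fact that the incoming and outgoing electron fields of arbitrarily high energy generate the whole field algebra.
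\end{abstract}

\maketitle

\section{Introduction}

Thermal equilibrium in quantum field theory is defined by the KMS condition \cite{HHW}. Whether a disturbed system finds its way back to a KMS state is a separate, dynamical question, known since the work of Robinson \cite{Robinson} as the problem of return to equilibrium. For interacting relativistic fields in four dimensions it has been studied in the sense of formal power series. Equilibrium states were constructed in this sense in \cite{FL}, and their stability under spatially localized interactions was shown in \cite{DFP}.

Brunetti, Fredenhagen and Pinamonti \cite{BFP} went beyond formal series for the Dirac field in a classical electromagnetic potential. They prove approach to equilibrium for small potentials, and they show that it fails in general as soon as the potential binds. The occupation numbers of the bound states are then conserved, and one arrives at non-equilibrium steady states (NESS).

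The Dirac field in an external potential is, however, a free field. In a plasma, a bound electron collides with other electrons and exchanges photons with its surroundings. One therefore expects that these NESS are an artefact of the external field approximation, and that only the distributions of Fermi--Dirac and Planck are compatible with stationarity. To decide this one has to control the interacting theory at infinite times.

The methods developed for such problems rely on a small parameter. For Fermi gases with a localized interaction, return to equilibrium was proved by Botvich and Malyshev \cite{BM} by summing the Dyson series uniformly in time, see also \cite{FMU,JOP}. This requires weak coupling and dispersive estimates which exclude bound states. Small systems coupled to a radiation field were treated at weak coupling by spectral methods \cite{JP96,BFS,DJ,FM}, and so was the absence of normal stationary states for reservoirs at different temperatures \cite{MMS}. A recent account of the spectral approach can be found in \cite{Review}. The spin-boson model with strong coupling and small tunneling is analyzed in \cite{KMS}, general spectral properties at strong coupling in \cite{Moller}, and a classical model without small parameter in \cite{JP98}. Relativistic quantum electrodynamics with cutoffs has been investigated at zero temperature \cite{BDG,Takaesu}, and the free energy of the Dirac field in static classical fields at positive temperature in \cite{BoMo}. We know of no earlier proof of return to equilibrium for this theory at any nonzero charge, nor for a three-dimensional Fermi gas with a localized pair interaction of arbitrary strength.

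In this paper we consider quantum electrodynamics in the Coulomb gauge, in the presence of a smooth external potential of compact support. The interaction is switched on in an arbitrary bounded region and has ultraviolet cutoffs. There is no infrared cutoff. We prove in Theorem \ref{th:main} that every normal state converges to the interacting KMS state. No time average is taken, and there is no restriction on the charge $e\neq0$, on the temperature, on the size of the cutoffs or on the bound states. The theorem also covers the model without photons, which is a Fermi gas with a localized pair interaction.

The same theorem contains a converse. Assume only that the electrons are thermally distributed above some energy. If a normal stationary state exists, then the electrons obey the Fermi--Dirac law throughout the continuum, and the photons obey Planck's law with the same temperature. Otherwise the relative entropy with respect to any normal state diverges in time. A divergence of this kind was anticipated at the end of \cite{BFP}.

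The mechanism behind the proof is that a thermal state contains electrons of every energy. A very fast electron crosses the interaction region along a light ray, and for it the first Born approximation becomes exact, whatever the value of $e$. The anticommutator of an outgoing with an incoming electron field therefore yields the integral of the interacting electromagnetic potential along light rays. From these integrals we recover all fields of the theory. On the other hand, a vector in the singular subspace of the Liouvillean satisfies the KMS condition with respect to every asymptotic field. Together these two facts determine the singular subspace.

Several of the tools are borrowed. Asymptotic fields for localized interactions are constructed by Cook's method, as in \cite{HK,Robinson}. The use of fast wave packets comes from the inverse scattering theory of Enss and Weder \cite{EW}, applied to the one-particle Dirac equation by Jung \cite{Jung}. The light ray transform was used to recover time dependent potentials by Stefanov \cite{Stefanov}. The idea of extracting the KMS condition from the behavior at large times goes back to \cite{HKT}.

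The argument gives no rate of convergence, and the cutoffs are not removed. The ultraviolet cutoff for the electrons may decrease arbitrarily fast but must not vanish, so sharp cutoffs for the electrons and lattice models are not covered.

We proceed as follows. Section \ref{se:model} introduces the model and its dynamics. In Section \ref{se:asymptotic} we construct the asymptotic fields and derive a reduction formula. Section \ref{se:generation} shows that these fields generate the field algebra. The thermodynamical consequences are drawn in Section \ref{se:equilibrium}. Three auxiliary results are proved in the Appendix.

\section{The interacting time evolution at finite temperature}\label{se:model}

\subsection{The free fields}
On $\mathcal H=L^2(\R^3,\C^4)$ we consider the Dirac operators
\[
D\doteq-i\vec\alpha\cdot\vec\nabla+m\gamma^0-\mu,\qquad h\doteq D+U,\qquad U\doteq A^0_{\rm ex}+\vec\alpha\cdot\vec A_{\rm ex}.
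\]
Here $m\ge0$, and the components of the external potential are real, smooth and compactly supported. The chemical potential $\mu\in\R$ does not affect the evolution of gauge invariant observables. The Dirac field $\psi(f)$ is antilinear in $f\in\mathcal H$ and satisfies $\{\psi(f),\psi(g)\}=0$ and $\{\psi(f),\psi(g)^*\}=\langle f,g\rangle$. Its free evolution is
\[
\tau^0_{-t}(\psi(f))=\psi(f_t),\qquad f_t\doteq e^{-ith}f .
\]
We use the GNS representation of the gauge invariant quasi-free state with
\[
\omega_0(\psi(g)^*\psi(f))=\langle f,n_D(h)g\rangle,
\]
where $n_D:\R\to(0,1)$ is a Borel function. Throughout the paper we assume that, for some $\beta>0$ and $E_0\in\R$,
\be\label{eq:tail}
n_D(E)=(1+e^{\beta E})^{-1}\qquad\text{for }E>E_0 .
\ee

The cutoff for the photons is a real, bounded, measurable and rapidly decreasing function $\varrho$ on $\R^3$. Photons with momenta outside $\Sigma\doteq\{\varrho\ne0\}$ do not interact and are omitted. The case $\varrho=0$ is allowed. Let $\mathfrak h$ be the space of transverse vector fields in $L^2(\Sigma,\C^3)$. The distribution of the photons is a measurable function $n:\Sigma\to(0,\infty)$ with
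\be\label{eq:n}
\int_\Sigma(1+n(k))\,\varrho(k)^2\,(|k|^{-1}+|k|)\,dk<\infty .
\ee
Let $\mathfrak h_n$ consist of those $f\in\mathfrak h$ for which $\|f\|_n^2\doteq\int(1+2n)|f|^2$ is finite. In the Araki--Woods representation \cite{AW}, the field $\Phi(f)$, $f\in\mathfrak h_n$, is the Segal field of $\sqrt{1+n}\,f\oplus\overline{\sqrt n f}$ on the bosonic Fock space over $\mathfrak h\oplus\overline{\mathfrak h}$. The Weyl operators $W(f)=e^{i\Phi(f)}$ are strongly continuous in $f\in\mathfrak h_n$. They have vacuum expectation value $e^{-\|f\|_n^2/4}$ and evolve by $\tau_t^0(W(f))=W(e^{it|k|}f)$. The vector potential is
\[
A_j(y)\doteq\Phi(g_{y,j}),\qquad g_{y,j}(k)\doteq(2\pi)^{-3/2}|k|^{-1/2}\varrho(k)\,e^{-ik\cdot y}P_\perp(k)\mathrm e_j ,
\]
with the transverse projection $P_\perp(k)$. By \eqref{eq:n} the map $y\mapsto g_{y,j}\in\mathfrak h_n$ is continuously differentiable, and $\mathrm{div}\vec A=0$.

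We speak of the \emph{thermal case} if $n_D(E)=(1+e^{\beta E})^{-1}$ for all $E$ and $n(k)=(e^{\beta|k|}-1)^{-1}$ on $\Sigma$. Condition \eqref{eq:n} is then automatic.

Let $\mathfrak H$ be the tensor product of the two representation spaces. Let $\M$ be the von Neumann algebra generated by the Dirac fields and the Weyl operators, and $\Omega_0$ the product vector, which represents the product state $\omega_0$. It is well known that $\M$ is a factor and that $\Omega_0$ is cyclic and separating \cite{AW,PS,DG}. We denote by $J$ the modular conjugation and by $L_0$ the generator of $\tau^0$ with $L_0\Omega_0=0$. The parity automorphism $\theta$ sends $\psi$ to $-\psi$ and fixes the Weyl operators. It is implemented by $\Pi X\Omega_0\doteq\theta(X)\Omega_0$. The number operator $N$ of the bosonic Fock space commutes with $L_0$, $J$, $\Pi$ and with the Dirac fields.

On the Dirac field, the modular group of $\omega_0$ is induced by the one-particle operator $\log(n_D(h)^{-1}-1)$. Hence, if the spectral support of $f$ with respect to $h$ is a compact subset of $(E_0,\infty)$, \eqref{eq:tail} gives
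\be\label{eq:modular}
\psi(f)\Omega_0=J\psi(e^{-\beta h/2}f)^*J\Omega_0,\qquad \psi(f)^*\Omega_0=J\psi(e^{\beta h/2}f)J\Omega_0 .
\ee

\subsection{The regularized interaction}
The cutoff for the electrons is a continuous function $\kappa$ with $0<\kappa(E)\le C(1+E^2)^{-1}$, for instance a Gaussian. The operator $\kappa(h)$ maps $\mathcal H$ boundedly into the Sobolev space $H^2$, whose elements are H\"older continuous. There are thus vectors $\kappa_{y,a}\in\mathcal H$, norm continuous in $y$, with $(\kappa(h)f)_a(y)=\langle \kappa_{y,a},f\rangle$. We define the regularized field and current, with $\alpha^0=1$, by
\[
\psi_a(y)\doteq\psi(\kappa_{y,a}),\qquad j^\nu(y)\doteq\frac12\sum_a\big[\psi_a(y)^*,(\alpha^\nu\psi(y))_a\big].
\]
They are bounded and norm continuous in $y$, and $\int\phi(y)^\dagger\psi(y)\,dy=\psi(\kappa(h)\phi)$ for continuous $\phi$ of compact support.

The spatial cutoff is a continuous function $\chi\ge0$ of compact support, such that $O\doteq\{\chi>0\}$ is not empty. The interaction is
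\be\label{eq:V}
V\doteq e\int\chi(y)\Big(\vec j(y)\cdot\vec A(y)+\frac12\varphi(y)j^0(y)\Big)dy,\qquad
\varphi(y)\doteq e\int w(y-y')\chi(y')j^0(y')\,dy',
\ee
where $e\in\R\setminus\{0\}$ and $w(y)=(4\pi|y|)^{-1}$. We shall only use that $w$ is real, even and locally square integrable, and that
\be\label{eq:injective}
\eta\in L^2(O),\quad w*\eta=0\text{ on }O\qquad\Longrightarrow\qquad\eta=0 .
\ee
For the Coulomb potential this follows by applying the Laplacian. It also holds for attractive or repulsive Yukawa and Gaussian potentials, whose Fourier transforms have a definite sign. Adding continuous real c-number functions to $j^\nu$ would not affect any of our arguments.

\subsection{Construction of the dynamics}
Let $\Dom\doteq\bigcap_p\mathrm{Dom}(N^p)$, with the norms $\|\xi\|_p\doteq\|(N+1)^p\xi\|$. Let $\Op$ be the $*$-algebra of continuous operators $Z$ on $\Dom$ which have a continuous formal adjoint $Z^*$. It contains the Dirac fields, the fields $\Phi(f)$, the Weyl operators and $V$. We put $\langle t\rangle\doteq(1+t^2)^{1/2}$ and
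\[
\tn Z_p\doteq\|(N+1)^pZ(N+1)^{-p-1/2}\|+\|(N+1)^pZ^*(N+1)^{-p-1/2}\| ,
\]
so that $\tn{\Phi(f)}_p\le C_p\|f\|_n$.

We need a way of saying that an element of $\Op$ belongs to a von Neumann algebra $\mathfrak N$. We call the linear functionals
\[
\ell(Z)=\langle Z^*\xi,x\eta\rangle-\langle\xi,xZ\eta\rangle,\qquad x\in\mathfrak N',\quad\xi,\eta\in\Dom,
\]
the \emph{test functionals} of $\mathfrak N$, and denote their common kernel by $\mathfrak N^w\subset\Op$. This is a $*$-algebra, because
\[
\langle Z_2^*Z_1^*\xi,x\eta\rangle=\langle Z_1^*\xi,xZ_2\eta\rangle=\langle\xi,xZ_1Z_2\eta\rangle,\qquad Z_1,Z_2\in\mathfrak N^w .
\]
A bounded element of $\Op$ lies in $\mathfrak N^w$ if and only if it lies in $\mathfrak N$. If $Z\in\mathfrak N^w$ is essentially selfadjoint on $\Dom$, then $xZ\subset\overline Zx$ for all $x\in\mathfrak N'$, so that $\overline Z$ is affiliated with $\mathfrak N$.

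\begin{lm}\label{lm:dynamics}
The operators $V$, $L_0+V$ and $L_0+V-JVJ$ are essentially selfadjoint on the vectors of bounded particle number $N$ in the domain of $L_0$. The unitaries $\Gamma_t\doteq e^{it(L_0+V)}e^{-itL_0}$ belong to $\M\cap\Op$. For $\xi\in\Dom$, the vectors $\Gamma_t\xi$ and $\Gamma_t^*\xi$ are continuously differentiable in $\Dom$, with $\dot\Gamma_t=i\Gamma_t\tau^0_t(V)$, and
\be\label{eq:growth}
\|e^{it(L_0+V)}\xi\|_p\le C_p\langle t\rangle^{2p}\|\xi\|_p,\qquad p\ge\tfrac12 .
\ee
\end{lm}
\begin{proof}
Each of the three operators has the form $X_0+X_1+X_1^*$. Here $X_0$ is selfadjoint and commutes with $N$, while $X_1$ raises $N$ by one and $X_1(N+1)^{-1/2}$ is bounded. Let $\xi$ be an eigenvector of the adjoint with eigenvalue $\pm i$, and let $\xi_j$ be its component with $N=j$. Taking imaginary parts of scalar products with $\xi_0+\dots+\xi_j$ gives
\[
\|\xi_0\|^2+\dots+\|\xi_j\|^2\le C\sqrt{j+1}\,\|\xi_j\|\|\xi_{j+1}\| .
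\]
Since $\sum_j\|\xi_j\|\|\xi_{j+1}\|<\infty$ and $\sum_j(j+1)^{-1/2}=\infty$, we get $\xi=0$.

As $V\in\M^w$, its closure is affiliated with $\M$, and the Trotter formula gives $\Gamma_t\in\M$. On vectors of bounded particle number the Dyson series for $\Gamma_t$ and $\Gamma_t^*$ converge in every norm $\|\cdot\|_p$, their $j$-th terms being bounded by $C^j|t|^j(j!)^{-1/2}$. The commutator $[V,(N+1)^{2p}]$ is form bounded by $C(N+1)^{2p-1/2}$. Hence
\[
\Big|\frac{d}{dt}\|\Gamma_t^*\xi\|_p^2\Big|\le C\|\Gamma_t^*\xi\|_{p-1/4}^2\le C\|\Gamma^*_t\xi\|_p^{2-1/(2p)}\|\xi\|^{1/(2p)} .
\]
Integration yields \eqref{eq:growth}. All statements then extend to $\Dom$ by continuity.
\end{proof}

The interacting time evolution is $\tau_t(Z)\doteq\Gamma_t\tau^0_t(Z)\Gamma_t^*$. It acts on $\M$ and on $\Op$ and commutes with $\theta$. On $\Dom$ it satisfies, for $Z\in\Op$,
\be\label{eq:duhamel}
\frac{d}{dt}\tau_t(\tau^0_{-t}(Z))=\tau_t\big(i[V,\tau^0_{-t}(Z)]\big),\qquad
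\|\tau_t(Z)\xi\|_p\le C_p\langle t\rangle^{4p+1}\tn Z_p\|\xi\|_{p+1/2},
\ee
for $p=0$ and for $p\ge\frac12$. The \emph{Liouvillean} $L$ is defined by $e^{itL}\doteq\Gamma_tJ\Gamma_tJe^{itL_0}$. This group implements $\tau$, preserves the natural cone, and commutes with $J$ and $\Pi$.

We use the following result of Derezi\'nski, Jak\v si\'c and Pillet \cite[Sections 3 and 5]{DJP}. Let $V$ be selfadjoint and affiliated with $\M$, and let $L_0+V$ and $L_0+V-JVJ$ be essentially selfadjoint on the intersections of the domains of their summands. Then $L$ is the closure of $L_0+V-JVJ$. If moreover $\omega_0$ is a $\beta$-KMS state for $\tau^0$ and $\Omega_0$ is in the domain of $e^{-\beta V/2}$, then $e^{-\beta(L_0+V)/2}\Omega_0$ exists, lies in the natural cone, is cyclic and separating, and defines a $\beta$-KMS state for $\tau$.

In the thermal case these hypotheses hold, by Lemma \ref{lm:dynamics} and because $\|V^j\Omega_0\|\le C^j\sqrt{j!}$. We denote the normalized vector by $\Omega$ and the state by $\omega$. Since $\M$ is a factor, $\omega$ is the only normal $\beta$-KMS state \cite[Section 5.3]{BR}. In particular $L\Omega=0$ and $\Pi\Omega=\Omega$.

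\section{Asymptotic fields and a reduction formula}\label{se:asymptotic}

\subsection{The source of the Dirac field}
From now on capital letters denote regularized wave functions, $F\doteq\kappa(h)f$ and $G\doteq\kappa(h)g$. We write $\|\cdot\|_O$ for the norm of $L^2(O,\C^4)$, and define
\begin{align*}
s(F)&\doteq e\int\chi(y)\,F(y)^\dagger\Big(\vec\alpha\cdot\vec A(y)\,\psi(y)+\frac12\{\varphi(y),\psi(y)\}\Big)dy,\\
Q(F,G)&\doteq e\int\chi(y)\,F(y)^\dagger\big(\varphi(y)+\vec\alpha\cdot\vec A(y)\big)G(y)\,dy,\\
R(F,G)&\doteq\frac{e^2}2\sum_{a,b}\iint\chi(y)\chi(y')w(y-y')\,\overline{F_b(y')}\,G_a(y)\,[\psi_b(y'),\psi_a(y)^*]\,dy\,dy' .
\end{align*}
The operator $Q$ describes direct scattering and $R$ exchange scattering.

\begin{lm}\label{lm:source}
On $\Dom$ we have $[\psi(f),V]=s(F)$ and $\{\psi(f),s(G)^*\}=Q(F,G)+R(F,G)$. Moreover,
\[
\tn{s(F)}_p\le C_p\|F\|_O,\qquad\tn{Q(F,G)}_p+\tn{R(F,G)}_p\le C_p\|F\|_O\|G\|_O .
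\]
If $F_\lambda\to0$ weakly and $G_\lambda$ is bounded in $L^2(O,\C^4)$, then $\tn{s(F_\lambda)}_p\to0$ and $\tn{R(F_\lambda,G_\lambda)}_p\to0$.
\end{lm}
\begin{proof}
The anticommutation relations give $\{\psi(f),\psi_a(y)^*\}=\overline{F_a(y)}$, and therefore
\be\label{eq:comm-j}
[\psi(f),j^\nu(y)]=F(y)^\dagger\alpha^\nu\psi(y).
\ee
This proves the first identity. The second follows from
\[
\big\{\psi(f),\tfrac12\{\varphi(y),\psi_a(y)^*\}\big\}=\overline{F_a(y)}\,\varphi(y)+\tfrac12\big[[\psi(f),\varphi(y)],\psi_a(y)^*\big].
\]
With respect to the norm $\tn\cdot_p$, the kernel of $Q$ is bounded, and the kernels of $s$ and $R$ are square integrable on $O$ and $O\times O$, respectively. This gives the bounds. The last two kernels can be approximated in $L^2$ by finite sums of fixed operators multiplied by functions of $y$, respectively by products of functions of $y$ and of $y'$. For such sums the stated convergence is obvious.
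\end{proof}

\subsection{Incoming and outgoing fields}
Let $\mathcal P_\pm$ be the space of those $f\in\mathcal H$ whose spectral support with respect to $h$ is a compact subset of $(E_0,\infty)$, and for which $F_t=e^{-ith}F$ satisfies
\be\label{eq:decay}
\|1_KF_t\|\le C_{K,p}\langle t\rangle^{-p}\qquad\text{for }\pm t\ge0,
\ee
for every compact $K\subset\R^3$ and every $p$. These spaces are invariant under $\phi(h)$ for every smooth function $\phi$. Indeed, one may assume that $\phi$ has compact support, and then $\phi(h)$ is a superposition of the operators $e^{ith}$ with a Schwartz weight.

\begin{lm}\label{lm:fields}
For $f\in\mathcal P_\pm$ the limit $\psi^\pm(f)\doteq\lim_{t\to\pm\infty}\tau_t(\psi(f_t))$ exists $*$-strongly and is an odd element of $\M\cap\Op$ of norm at most $\|f\|$. On $\Dom$,
\be\label{eq:YF}
\psi^\pm(f)=\psi(f)-i\int_0^{\pm\infty}\tau_t(s(F_t))\,dt .
\ee
Furthermore $\tau_{-r}(\psi^\pm(f))=\psi^\pm(f_r)$, and for all $\xi\in\Dom$ and all $p$
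\be\label{eq:escape}
\|(\psi^\pm(f_r)-\psi(f_r))\xi\|+\|(\psi^\pm(f_r)-\psi(f_r))^*\xi\|=O(|r|^{-p}),\qquad r\to\pm\infty .
\ee
\end{lm}
\begin{proof}
By \eqref{eq:duhamel} and Lemma \ref{lm:source}, the derivative of $\tau_t(\psi(f_t))$ is $-i\tau_t(s(F_t))$. The decay \eqref{eq:decay} beats the polynomial growth in \eqref{eq:duhamel}. Hence the integral in \eqref{eq:YF} and its adjoint converge in the topology of $\Dom$. Since $\|\tau_t(\psi(f_t))\|=\|f\|$, the convergence extends to $\mathfrak H$. The covariance under $\tau$ follows from the definition. Finally, by \eqref{eq:YF} the left hand side of \eqref{eq:escape} is bounded by a multiple of $|\int_0^{\pm\infty}\langle t\rangle\|F_{t+r}\|_O\,dt|$.
\end{proof}

We call the operators $\psi^\pm(f)$, $f\in\mathcal P_\pm$, and their adjoints \emph{asymptotic fields}. They are entire analytic for $\tau$, with
\be\label{eq:analytic}
\tau_z(\psi^\pm(f))=\psi^\pm(e^{i\bar zh}f),\qquad\tau_z(\psi^\pm(f)^*)=\psi^\pm(e^{izh}f)^* .
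\ee
In particular, the set of asymptotic fields is invariant under $\tau_z$ for all $z\in\C$.

The next lemma is an operator version of the reduction formula of Lehmann, Symanzik and Zimmermann.

\begin{lm}\label{lm:LSZ}
For $f\in\mathcal P_-$ and $g\in\mathcal P_+$ we have on $\Dom$, with absolutely convergent integrals,
\be\label{eq:LSZ}
\begin{split}
\{\psi^+(g)^*,\psi^-(f)\}=\langle f,g\rangle&+i\int\tau_t\big(Q(F_t,G_t)+R(F_t,G_t)\big)\,dt\\
&-\iint_{t<t'}\big\{\tau_{t'}(s(G_{t'})^*),\tau_t(s(F_t))\big\}\,dt\,dt' .
\end{split}
\ee
\end{lm}
\begin{proof}
Put $X(t)=\tau_t(\psi(f_t))$ and $Y(t)=\tau_t(\psi(g_t))^*$. Since $\{Y(t),X(t)\}=\langle f,g\rangle$,
\[
\{Y(T),X(-T)\}=\langle f,g\rangle+\int_{-T}^T\Big(\{\dot Y(t'),X(t')\}-\int_{-T}^{t'}\{\dot Y(t'),\dot X(t)\}\,dt\Big)dt' .
\]
We insert $\dot X(t)=-i\tau_t(s(F_t))$ and $\dot Y(t)=i\tau_t(s(G_t)^*)$ and use Lemma \ref{lm:source}. For $t\le t'$ one has $\max(|t|,|t'|)=\max(-t,t')$. Hence \eqref{eq:decay}, together with $\|F_t\|_O\le\|F\|$ and $\|G_t\|_O\le\|G\|$, gives
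\be\label{eq:dominate}
\|F_t\|_O\,\|G_{t'}\|_O\le C_p(\langle t\rangle+\langle t'\rangle)^{-p},\qquad t\le t' .
\ee
In view of \eqref{eq:duhamel} we may let $T\to\infty$.
\end{proof}

\section{Reconstruction of the fields from scattering at high energy}\label{se:generation}

Let $\B\subset\M$ be the von Neumann algebra generated by the asymptotic fields. It is invariant under $\tau$. Our aim in this section is to prove that $\B=\M$.

\subsection{Fast wave packets}
Fix $v\in S^2$, a unit spinor $\zeta$ with $(\vec\alpha\cdot v)\zeta=\zeta$, and a function $u$ with $\hat u\in C_c^\infty(\R^3)$. The external potential enters through the eikonal phases
\[
\vartheta^\pm(t,y)\doteq\int_{\pm\infty}^ta(y-(t-r)v)\,dr,\qquad a\doteq A^0_{\rm ex}+v\cdot\vec A_{\rm ex}.
\]

\begin{lm}\label{lm:packets}
For large $\lambda$ there are $f^\pm_\lambda\in\mathcal P_\pm$ with the following properties. The vectors $F_\lambda^\pm=\kappa(h)f_\lambda^\pm$ are bounded and satisfy \eqref{eq:decay}, uniformly in $\lambda$. For every $t$,
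\be\label{eq:eikonal}
\lim_{\lambda\to\infty}e^{-i\lambda(v\cdot y-t)}(F^\pm_\lambda)_t(y)=e^{i\mu t}e^{-i\vartheta^\pm(t,y)}u(y-tv)\,\zeta\qquad\text{in }\mathcal H .
\ee
In particular $(F_\lambda^\pm)_t\to0$ weakly.
\end{lm}
\begin{proof}
The constant $\mu$ only shifts the spectrum and produces the factor $e^{i\mu t}$, so we take $\mu=0$. Let $\phi_\lambda$ be the positive energy part, with respect to $D$, of $e^{i\lambda v\cdot y}u(y)\zeta$. With $E(k)=\sqrt{k^2+m^2}$ and $P_+(k)=\frac12(1+(\vec\alpha\cdot k+m\gamma^0)/E(k))$,
\[
(e^{-itD}\phi_\lambda)(y)=(2\pi)^{-3/2}e^{i\lambda v\cdot y}\int e^{i(q\cdot y-tE(\lambda v+q))}P_+(\lambda v+q)\zeta\,\hat u(q)\,dq .
\]
On the support of $\hat u$ and for large $\lambda$ we have $|\nabla E|\ge\frac12$, and all derivatives of $E$ and $P_+$ are bounded uniformly in $\lambda$. Integration by parts gives $\|1_Ke^{-itD}\phi_\lambda\|\le C_{K,p}\langle t\rangle^{-p}$ for all $t$, uniformly in $\lambda$. As $U$ has compact support, Cook's argument shows that $F_\lambda^\pm\doteq\lim_{t\to\pm\infty}e^{ith}e^{-itD}\phi_\lambda$ exists, and that
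\be\label{eq:cook}
\|e^{-ith}F^\pm_\lambda-e^{-itD}\phi_\lambda\|\le C_p\langle t\rangle^{-p},\qquad\pm t\ge0 .
\ee
This gives \eqref{eq:decay}. The spectral measure of $F^\pm_\lambda$ for $h$ is that of $\phi_\lambda$ for $D$. It is thus supported within a bounded distance from $\lambda$, and $f^\pm_\lambda\doteq\kappa(h)^{-1}F_\lambda^\pm$ belongs to $\mathcal P_\pm$.

To prove \eqref{eq:eikonal}, put $P=\frac12(1+\vec\alpha\cdot v)$. Then $P\vec\alpha P=vP$ and $P\gamma^0P=0$, so that $PhP=(-iv\cdot\vec\nabla+a)P$. Moreover
\[
h_\lambda\doteq e^{-i\lambda v\cdot y}he^{i\lambda v\cdot y}-\lambda=h-2\lambda(1-P).
\]
For a Schwartz function $\phi=P\phi$ let
\[
\phi(t,y)\doteq\phi(y-tv)\exp\Big(-i\int_0^ta(y-(t-r)v)\,dr\Big),
\]
which solves $i\partial_t\phi(t)=PhP\phi(t)$. The function $\tilde\phi(t)=\phi(t)+(2\lambda)^{-1}(1-P)h\phi(t)$ satisfies $(i\partial_t-h_\lambda)\tilde\phi=O(\lambda^{-1})$ in $\mathcal H$, locally uniformly in $t$. Hence $e^{-ith_\lambda}\phi\to\phi(t)$, and by density this holds for all $\phi\in P\mathcal H$. The same is true with $U=0$.

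By \eqref{eq:cook}, $(F^\pm_\lambda)_t$ differs from $e^{-i(t-T)h}e^{-iTD}\phi_\lambda$ by $O(|T|^{-1})$ as $T\to\pm\infty$, uniformly in $\lambda$. Also $e^{-i\lambda v\cdot y}\phi_\lambda\to u\zeta$. We apply the convergence just proved to both unitary groups and then let $T\to\pm\infty$. This gives \eqref{eq:eikonal}.
\end{proof}

The norm of $f^\pm_\lambda$ grows like the inverse of the cutoff function. This does no harm, because $\psi^\pm(f^\pm_\lambda)$ lies in $\B$ exactly, and only $F^\pm_\lambda$ enters the integrals in \eqref{eq:YF} and \eqref{eq:LSZ}.

\subsection{The fields in the interaction region}

\begin{proposition}\label{prop:potentials}
For $y\in O$ the operators $\varphi(y)$, $A_j(y)$ and $j^0(y)$ belong to $\B^w$.
\end{proposition}
\begin{proof}
Let $\ell$ be a test functional of $\B$, and put
\[
b^0(t,y)\doteq\chi(y)\,\ell(\tau_t(\varphi(y))),\qquad \vec c(t,y)\doteq\ell(\tau_t(\vec A(y))),\qquad\vec b\doteq\chi\vec c .
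\]
These functions are continuous, and $\vec c$ is continuously differentiable in $y$ with $\mathrm{div}\,\vec c=0$. By \eqref{eq:duhamel}, $b^0$, $\vec c$ and the spatial derivatives of $\vec c$ are $O(\langle t\rangle)$, locally uniformly in $y$.

We apply $\ell$ to \eqref{eq:LSZ}. For $f$ we take the incoming packet of Lemma \ref{lm:packets} with data $(v,\zeta,u)$, and for $g$ the outgoing packet with data $(v,\zeta,u')$. The anticommutator on the left and the scalar $\langle f,g\rangle$ lie in $\B^w$, so they drop out for every $\lambda$.

Now let $\lambda\to\infty$. The bound \eqref{eq:dominate} is uniform in $\lambda$, so that dominated convergence applies to all time integrals. The term with $R$ and the double integral tend to zero, by Lemma \ref{lm:source} and the weak convergence of the packets. In the term with $Q$ the oscillating factors cancel. We have $\zeta^\dagger\vec\alpha\zeta=v$ and
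\[
\vartheta^-(t,y)-\vartheta^+(t,y)=\Theta(y-tv),\qquad\Theta(z)\doteq\int_\R a(z+rv)\,dr .
\]
After the substitution $z=y-tv$, and since $e\neq0$, we obtain
\[
\int\overline{u(z)}\,u'(z)\,e^{i\Theta(z)}I_v(z)\,dz=0,\qquad I_v(z)\doteq\int(b^0+v\cdot\vec b)(t,z+tv)\,dt .
\]
The function $I_v$ is continuous and polynomially bounded. The admissible $u'$ are dense in Schwartz space, and $u$ can be chosen different from zero at any given point. Hence $I_v=0$ for every $v\in S^2$. By Lemma \ref{lm:lightray} in the Appendix, $b^0=0$ and $\vec b=0$. Taking $t=0$ proves the claim for $\varphi$ and $\vec A$.

Finally, $\ell(\varphi(y))=0$ for $y\in O$ says that the convolution of $w$ with $\chi\,\ell(j^0(\cdot))$ vanishes on $O$. By \eqref{eq:injective}, $\ell(j^0(y))=0$ for $y\in O$.
\end{proof}

\begin{proposition}\label{prop:dirac}
For $y\in O$ the operators $\psi_a(y)$ belong to $\B$.
\end{proposition}
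\begin{proof}
Let $\eta\in C_c(O)$ and $Z_\lambda\doteq\int\eta(y)e^{i\lambda v\cdot y}j^0(y)\,dy$. These operators are uniformly bounded and commute with $N$. By Proposition \ref{prop:potentials} they belong to $\B$. From \eqref{eq:YF} and \eqref{eq:comm-j} we get
\[
[\psi^-(f^-_\lambda),Z_\lambda]=\int\eta(y)e^{i\lambda v\cdot y}F^-_\lambda(y)^\dagger\psi(y)\,dy+i\int_{-\infty}^0\big[\tau_t(s((F^-_\lambda)_t)),Z_\lambda\big]\,dt .
\]
The left hand side is annihilated by every test functional $\ell$ of $\B$. The last term and its adjoint tend to zero on $\Dom$, by Lemmata \ref{lm:source} and \ref{lm:packets} and dominated convergence. Thus \eqref{eq:eikonal} yields
\[
\int\eta(y)\,e^{i\vartheta^-(0,y)}\,\overline{u(y)}\,\ell(\zeta^\dagger\psi(y))\,dy=0 .
\]
Since $\eta$ and $u$ are arbitrary, $\zeta^\dagger\psi(y)\in\B$ for $y\in O$. The spinors $\zeta$ which belong to two opposite directions $v$ span $\C^4$.
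\end{proof}

\subsection{The whole field algebra}

\begin{thm}\label{th:generation}
The asymptotic fields generate $\M$.
\end{thm}
\begin{proof}
The interaction \eqref{eq:V} involves only $\psi_a(y)$ and $A_j(y)$ with $y\in O$. By Propositions \ref{prop:potentials} and \ref{prop:dirac} it belongs to $\B^w$, and hence $e^{itV}\in\B$. The Trotter formula
\[
e^{itL_0}=\mathop{\text{s-lim}}_{j\to\infty}\big(e^{it(L_0+V)/j}e^{-itV/j}\big)^j
\]
applies, because the common domain of $L_0+V$ and $V$ contains a core for $L_0$. Both factors normalize $\B$. Therefore $\B$ is invariant under the free evolution $\tau^0$.

It follows that $\B$ contains $\psi(e^{ith}\kappa(h)\phi)$ for all $t\in\R$ and $\phi\in C_c(O,\C^4)$. The fields $A_j(y)$, $y\in O$, are essentially selfadjoint on $\Dom$ and thus affiliated with $\B$. So $\B$ also contains $W(f)$ for all $f$ in the real span of the functions $e^{it|k|}g_{y,j}$ with $y\in O$. By Lemma \ref{lm:cyclic} in the Appendix, these two families of test functions are total in $\mathcal H$ and dense in $\mathfrak h_n$, respectively. Hence $\B=\M$.
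\end{proof}

\section{Approach to equilibrium and absence of stationary states}\label{se:equilibrium}

\subsection{The singular subspace of the Liouvillean}
Let $\mathfrak H_{\rm s}$ be the orthogonal complement of the absolutely continuous subspace of $L$. It includes all eigenvectors and is invariant under $\Pi$. To an asymptotic field $b$ we associate
\[
b'\doteq J\tau_{i\beta/2}(b^*)J\in\M' .
\]
We also use the set $\mathcal A\subset\M\cap\Op$ of all products of a Weyl operator with finitely many factors $\psi(\kappa(h)\phi)$ or $\psi(\kappa(h)\phi)^*$, where $\phi\in C_c^\infty$. The set $\mathcal A\Omega_0\subset\Dom$ is total in $\mathfrak H$.

\begin{proposition}\label{prop:singular}
Let $\xi\in\mathfrak H_{\rm s}$ be a unit vector with $\Pi\xi=\varepsilon\xi$, $\varepsilon=\pm1$. Then
\be\label{eq:bb'}
b\,\xi=\varepsilon\,b'\xi
\ee
for every asymptotic field $b$, and $\nu\doteq\langle\xi,\cdot\,\xi\rangle$ is a $\beta$-KMS state of $(\M,\tau)$.
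\end{proposition}
\begin{proof}
Consider the bounded operator $T_b\doteq b-b'\Pi$. Since $e^{irL}$ commutes with $J$ and $\Pi$, we have $T_be^{irL}=e^{irL}T_{\tau_{-r}(b)}$. Let $b=\psi^\pm(f)$ and $X\in\mathcal A$. We use \eqref{eq:analytic}, and apply \eqref{eq:escape} to $f$ and to $e^{-\beta h/2}f$. Up to an error $O(|r|^{-p})$ as $r\to\pm\infty$, the vector $T_{\tau_{-r}(b)}X\Omega_0$ then equals
\[
\big(\psi(f_r)-J\psi(e^{-\beta h/2}f_r)^*J\,\Pi\big)X\Omega_0=\big(\psi(f_r)X-\theta(X)\psi(f_r)\big)\Omega_0 ,
\]
where we used \eqref{eq:modular}. The graded commutator on the right is bounded by a finite sum of terms $C|\langle\kappa(h)\phi,f_r\rangle|=C|\langle\phi,F_r\rangle|$. By \eqref{eq:decay} it is $O(|r|^{-p})$ as well. The same computation applies to $b=\psi^\pm(f)^*$.

Let $E_L$ be the spectral measure of $L$. We have shown that, for every $\eta\in\mathfrak H$, the Fourier transform of the complex measure $\langle\eta,T_bE_L(\cdot)X\Omega_0\rangle$ is square integrable on a half-line. By Lemma \ref{lm:riesz} in the Appendix this measure is absolutely continuous. Hence $T_bE_L(\Lambda)=0$ for every Borel set $\Lambda$ of Lebesgue measure zero, and $T_b$ vanishes on $\mathfrak H_{\rm s}$. This is \eqref{eq:bb'}.

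For an asymptotic field $b$, the operator $c=\tau_{i\beta}(b)$ is again an asymptotic field, and $(c')^*=(b^*)'$. Using \eqref{eq:bb'} twice we find, for all $X\in\M$,
\[
\nu(X\tau_{i\beta}(b))=\varepsilon\langle\xi,Xc'\xi\rangle=\varepsilon\langle(b^*)'\xi,X\xi\rangle=\langle b^*\xi,X\xi\rangle=\nu(bX).
\]
By iteration, this identity extends to polynomials $b$ in the asymptotic fields. These form a $\tau$-invariant $*$-algebra of entire elements, which is $\sigma$-weakly dense in $\M$ by Theorem \ref{th:generation}. This is the KMS condition \cite[Definition 5.3.1]{BR}.
\end{proof}

Far away from the interaction region, a normal KMS state must look like an equilibrium state of the free theory. The next lemma makes this precise. We denote by $\mathcal H_{\rm ac}$ the absolutely continuous subspace of $h$.

\begin{lm}\label{lm:planck}
If $(\M,\tau)$ has a normal $\beta$-KMS state $\nu$, then
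\be\label{eq:FDP}
n_D(h)=(1+e^{\beta h})^{-1}\ \text{ on }\mathcal H_{\rm ac},\qquad n(k)=(e^{\beta|k|}-1)^{-1}\ \text{ a.e.\ on }\Sigma .
\ee
\end{lm}
\begin{proof}
Let $X,Y$ be either two Weyl operators, or $X=\psi(f)$ and $Y=\psi(f)^*$ with $f\in\mathcal H_{\rm ac}$. Put $X_r=\tau^0_{-r}(X)$ and $Y_r=\tau^0_{-r}(Y)$. We claim that $\tn{[V,Y_r]}_0\to0$ as $r\to\infty$. For the Dirac field this follows from Lemma \ref{lm:source}, since $F_r\to0$ weakly. For Weyl operators it follows from
\[
\|[V,W(e^{-ir|k|}f)]\|\le C\sup_{y\in O,\,j}|\langle g_{y,j},e^{-ir|k|}f\rangle|
\]
and the Riemann--Lebesgue lemma. By \eqref{eq:duhamel}, the bounded operators $\tau_t(Y_r)-\tau^0_t(Y_r)$ therefore tend to zero $*$-strongly for each $t$.

Next, $X_r\tau_t^0(Y_r)$ converges weakly to the scalar $\omega_0(X\tau^0_t(Y))$, and similarly for the opposite order. It suffices to check this between vectors of $\mathcal A\Omega_0$, where it follows from the Weyl relations, Wick's theorem and the Riemann--Lebesgue lemma.

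The KMS condition is equivalent to
\[
\int\gamma(t)\,\nu(X_r\tau_t(Y_r))\,dt=\int\gamma(t+i\beta)\,\nu(\tau_t(Y_r)X_r)\,dt,\qquad\hat\gamma\in C_c^\infty(\R),
\]
see \cite[Proposition 5.3.12]{BR}. Letting $r\to\infty$, we obtain the same identity for $\omega_0$, $\tau^0$, $X$ and $Y$. For the Dirac field it says that $e^{-\beta E}(1-n_D(E))=n_D(E)$ almost everywhere with respect to the spectral measure of $f$. For the photons we take $X=W(\sigma f)$ and $Y=W(\sigma'f)$ and differentiate at $\sigma=\sigma'=0$. This gives the KMS condition for the two-point function $\frac12\int|f|^2((1+n)e^{it|k|}+ne^{-it|k|})\,dk$. As $f$ is arbitrary, $e^{-\beta|k|}(1+n)=n$ almost everywhere.
\end{proof}

\subsection{Return to equilibrium and relative entropy}
We can now prove the main result. We write $\mathscr S(\nu,\nu')$ for Araki's relative entropy \cite{Araki}, with the convention that it reduces to $\mathrm{Tr}\,\rho_\nu(\log\rho_\nu-\log\rho_{\nu'})$ for density matrices.

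\begin{thm}\label{th:main}
Consider the model of Section \ref{se:model}, with any $e\ne0$, any $\beta>0$, any smooth external potential of compact support, and any cutoffs $\kappa$, $\varrho$, $\chi$ of the kind specified there.
\begin{enumerate}
\item[(i)] In the thermal case, $L\Omega=0$ and the spectrum of $L$ on the orthogonal complement of $\Omega$ is purely absolutely continuous. For every normal state $\nu$ and every $X\in\M$,
\[
\lim_{t\to\pm\infty}\nu(\tau_t(X))=\omega(X).
\]
\item[(ii)] Assume \eqref{eq:tail} and \eqref{eq:n}, and suppose that one of the two identities in \eqref{eq:FDP} fails. Then the spectrum of $L$ is purely absolutely continuous and there is no normal $\tau$-invariant state. For all normal states $\nu,\nu'$,
\[
\lim_{t\to\pm\infty}\mathscr S(\nu\circ\tau_t,\nu')=\infty .
\]
\end{enumerate}
\end{thm}
\begin{proof}
(i) Let $\xi\in\mathfrak H_{\rm s}$ be a unit vector of parity $\varepsilon$. By Proposition \ref{prop:singular} and the uniqueness of the normal KMS state, $\xi$ represents $\omega$. Hence $SX\Omega\doteq X\xi$, $X\in\M$, defines an isometry $S\in\M'$, and $\Pi S\Pi=\varepsilon S$. Relation \eqref{eq:bb'} holds both for $\xi$ and for $\Omega$, so that
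\[
Sb'\Omega=Sb\Omega=b\xi=\varepsilon b'S\Omega .
\]
Since $\Omega$ separates $\M'$, we get $Sb'=\varepsilon b'S$. The operators $b'$ are odd and form a selfadjoint set, which generates $\M'$ by Theorem \ref{th:generation}.

If $\varepsilon=1$, then $S$ lies in the center of $\M'$, and $\xi$ is a multiple of $\Omega$. If $\varepsilon=-1$, then $\Pi S$ commutes with $\M'$, and in particular with $S^*$. This gives $SS^*=-S^*S$, which is impossible for an isometry. We conclude that $\mathfrak H_{\rm s}=\C\Omega$.

By the Riemann--Lebesgue lemma, $e^{itL}$ converges weakly to the projection onto $\Omega$. For $x,x'\in\M'$ we therefore have
\[
\langle x\Omega,\tau_t(X)x'\Omega\rangle=\langle x'^*x\Omega,e^{itL}X\Omega\rangle\longrightarrow\langle x\Omega,x'\Omega\rangle\,\omega(X).
\]
Being bounded, $\tau_t(X)$ converges $\sigma$-weakly to $\omega(X)1$.

(ii) By Lemma \ref{lm:planck} there is no normal $\beta$-KMS state, so $\mathfrak H_{\rm s}=\{0\}$ by Proposition \ref{prop:singular}. Let $\xi_\nu$ be the vector of the natural cone which represents $\nu$. Then $\xi_{\nu\circ\tau_t}=e^{-itL}\xi_\nu$, and this tends to zero weakly. In particular $\nu$ is not invariant. Jensen's inequality for the relative modular operator gives
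\[
\mathscr S(\nu,\nu')=-\langle\xi_\nu,\log\Delta_{\nu'\nu}\,\xi_\nu\rangle\ge-2\log\langle\xi_\nu,\Delta_{\nu'\nu}^{1/2}\xi_\nu\rangle=-2\log\langle\xi_\nu,\xi_{\nu'}\rangle
\]
whenever the left hand side is finite. Replacing $\nu$ by $\nu\circ\tau_t$ proves the divergence.
\end{proof}

We finally return to the external field problem. The one-particle generator used in \cite{BFP} is unitarily equivalent to $h$, with $\mu=0$. Under this equivalence, the NESS found there are quasi-free states whose one-particle density differs from $(1+e^{\beta h})^{-1}$ only on finitely many bound states. By the criterion of Powers and St{\o}rmer \cite{PS}, their products with the Planck state are normal states of $\M$ in the thermal case. For $e=0$ they are stationary, so the condition $e\neq0$ cannot be dropped. For every $e\ne0$ they all converge to the same equilibrium state $\omega$. This is so even if $\varrho=0$, and even if the region $O$ is small and far away from the support of the external potential.

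\appendix
\section{}

\subsection{The light ray transform}
The following lemma adapts the Fourier argument of \cite{Stefanov} to transverse vector potentials which may grow in time.

\begin{lm}\label{lm:lightray}
Let $b^0$ and $\vec c$ be continuous on $\R\times\R^3$. Suppose that $b^0$ vanishes for $y$ outside a compact set, and that $\vec c$ is continuously differentiable in $y$ with $\mathrm{div}\,\vec c=0$. Suppose that $b^0$, $\vec c$ and the spatial derivatives of $\vec c$ are polynomially bounded in $t$, locally uniformly in $y$. Put $\vec b=\chi\vec c$. If
\[
\int(b^0+v\cdot\vec b)(t,z+tv)\,dt=0\qquad\text{for all }v\in S^2,\ z\in\R^3,
\]
then $b^0=0$ and $\vec b=0$.
\end{lm}
\begin{proof}
Let $\gamma(t)=\int\hat\gamma(E)e^{-iEt}dE$ with $\hat\gamma\in C_c^\infty((-\Lambda,\Lambda))$, and let $\eta(y)=\int\hat\eta(q)e^{iq\cdot y}dq$ with $\hat\eta\in C_c^\infty(\{|q|>\Lambda\})$. For $d\in\R^3$ define
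\[
M_v(z)\doteq\int e^{iq\cdot z}\,\hat\gamma(v\cdot q)\,\hat\eta(q)\,\frac{|q|^3\;v\cdot(q\times d)}{\pi(|q|^2-(v\cdot q)^2)}\,dq .
\]
These are Schwartz functions, uniformly in $v$. The hypothesis and Fubini's theorem give
\be\label{eq:average}
\iint\Big(\int_{S^2}M_v(y-tv)\,(b^0+v\cdot\vec b)(t,y)\,dv\Big)dt\,dy=0 .
\ee
For fixed $q$ we parametrize $v$ by $E=v\cdot q$ and by the angle $\phi$ around $q$, so that $dv=|q|^{-1}dE\,d\phi$. Then
\[
\int_0^{2\pi}v\cdot(q\times d)\,d\phi=0,\qquad\int_0^{2\pi}v\,\big(v\cdot(q\times d)\big)\,d\phi=\pi\Big(1-\frac{E^2}{|q|^2}\Big)\,q\times d .
\]
Thus \eqref{eq:average} becomes $\int(\vec\nabla\eta\times d)\cdot\vec b_\gamma\,dy=0$, where the subscript $\gamma$ denotes smearing with $\gamma$ in time. This means that the Fourier transform of $\mathrm{curl}\,\vec b_\gamma$ vanishes for $|q|>\Lambda$. It is an entire function, because $\vec b_\gamma$ has compact support. Hence $\mathrm{curl}\,\vec b_\gamma=0$, and $\vec b_\gamma=\vec\nabla\sigma$ with $\sigma\in C^1_c(\R^3)$. Consequently
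\[
\int\chi\,|\vec c_\gamma|^2\,dy=\int\vec\nabla\sigma\cdot\overline{\vec c_\gamma}\,dy=0 .
\]
As $\chi\ge0$, we obtain $\vec b_\gamma=0$. The admissible $\gamma$ are dense in Schwartz space, so $\vec b=0$.

We now repeat the argument with the fraction in $M_v$ replaced by $|q|/2\pi$. Then \eqref{eq:average} becomes $\int\eta\,b^0_\gamma\,dy=0$, and $b^0=0$ follows in the same way.
\end{proof}

\subsection{Cyclicity of localized test functions}
The first part of the next lemma is the one-particle form of the Reeh--Schlieder property, cf.\ \cite{Strohmaier}. We use Aronszajn's theorem \cite{Aronszajn}: a smooth vector valued function on $\R^4$ which locally satisfies $|\Delta u|\le C(|u|+|\nabla u|)$, and which vanishes on a nonempty open set, vanishes identically.

\begin{lm}\label{lm:cyclic}
The vectors $e^{ith}\kappa(h)\phi$, with $t\in\R$ and $\phi\in C_c(O,\C^4)$, are total in $\mathcal H$. The real span of the functions $e^{it|k|}g_{y,j}$, with $t\in\R$, $y\in O$ and $j=1,2,3$, is dense in $\mathfrak h_n$.
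\end{lm}
\begin{proof}
Let $f$ be orthogonal to the first family. By uniqueness of the Fourier transform of measures, $\rho(h)\kappa(h)f$ vanishes on $O$ for every bounded Borel function $\rho$. Hence the smooth function
\[
u(\sigma,y)\doteq\big(e^{\sigma h}1_{[-\Lambda,\Lambda]}(h)\kappa(h)f\big)(y)
\]
vanishes on $\R\times O$. It satisfies $(\partial_\sigma^2+\Delta_y)u=(h^2+\Delta_y)u$, and $h^2+\Delta_y$ is a differential operator of first order with bounded coefficients. So $u=0$. Since $\Lambda$ is arbitrary and $\kappa>0$, we get $f=0$.

Let $f\in\mathfrak h_n$ be orthogonal to the second family with respect to the real scalar product of $\mathfrak h_n$. Then
\[
\mathrm{Re}\int e^{it|k|-ik\cdot y}c_j(k)\,dk=0,\qquad c_j\doteq(1+2n)|k|^{-1/2}\varrho\,\overline{f_j}\in L^1,
\]
for all $t$ and all $y\in O$. As functions of $t$, the integral and its complex conjugate are Fourier transforms of measures carried by $(0,\infty)$ and by $(-\infty,0)$. Both measures therefore vanish. So the entire function $y\mapsto\int_{|k|\le\Lambda}e^{-ik\cdot y}c_j(k)\,dk$ vanishes on $O$, for every $\Lambda$. Thus $c_j=0$ and $f=0$.
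\end{proof}

\subsection{Decay on a half-line}
The theorem of F.\ and M.\ Riesz states that a complex measure on $\R$ whose Fourier transform vanishes on a half-line is absolutely continuous \cite[Theorem 8.2.7]{Rudin}. We need the following well known consequence.

\begin{lm}\label{lm:riesz}
A complex measure $\sigma$ on $\R$ whose Fourier transform is square integrable on a half-line is absolutely continuous.
\end{lm}
\begin{proof}
Write $\hat\sigma(t)=\int e^{-itx}d\sigma(x)$. After a reflection we may assume that $\hat\sigma\in L^2(0,\infty)$. Let $g\in L^2(\R)$ have Fourier transform $\hat\sigma1_{(0,\infty)}$, and let $\rho(x)=(1+ix)^{-1}=\int_0^\infty e^{-r-irx}dr$. Then $\rho g$ is integrable. For $t>0$, both $\rho\sigma$ and $\rho g$ have Fourier transform $\int_0^\infty e^{-r}\hat\sigma(t+r)\,dr$. Hence $\rho\sigma-\rho g\,dx$ is absolutely continuous. Since $\rho$ has no zeros, so is $\sigma$.
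\end{proof}

\end{document}
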